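\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bd}{\partial_{\infty}\Gamma}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\res}{\mathbin{\llcorner}}

\title{On Anosov subgroups whose limit sets have finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Borel Anosov subgroup of a real semisimple Lie group is virtually isomorphic to a uniform lattice of rank one if its limit set in some flag manifold has topological dimension $p\geq 1$ and finite $p$-dimensional Hausdorff measure. In $\SL_d(\R)$ such a group is virtually a surface group, for every $d$. We also prove that a Zariski dense Anosov subgroup of a complex simple Lie group of higher rank never has such a limit set.
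\end{abstract}

\maketitle

\section{Introduction}

Anosov subgroups of a semisimple Lie group $G$, defined by Labourie \cite{Labourie} and Guichard--Wienhard \cite{GW}, are word hyperbolic groups $\Gamma$ whose Gromov boundary $\bd$ is realized as a limit set $\Lambda_P$ in a flag manifold $G/P$. The group is \emph{Borel Anosov} if it is Anosov for a minimal parabolic subgroup, and hence for every $P$. The basic examples in higher rank are Hitchin surface groups. Although they are usually Zariski dense, their limit sets in Grassmannians are $C^1$ curves.

Sambarino asked whether every Borel Anosov subgroup of $\SL_d(\R)$ is virtually free or virtually a surface group. Pozzetti--Tsouvalas \cite{PT} asked whether every Borel Anosov subgroup of $\SL_d(\C)$, $d\geq4$, is virtually a convex cocompact Kleinian group. The known restrictions \cite{CT,Tso,Dey,PT,DGR,KN} depend on the ambient group; for example, Dey answers the first question when $d\neq5$ and $d\not\equiv0,\pm1 \pmod 8$. They come from the transversality of the limit set. Transversality alone gives no bound independent of $d$, since Evans--Riestenberg \cite{ER} found transverse spheres of arbitrarily large dimension in full flag manifolds.

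Throughout, $p=\dim\bd$, which equals $\operatorname{vcd}(\Gamma)-1$ by \cite{BM}, and $\Hm^p$ is the Hausdorff measure of a Riemannian metric on $G/P$. One always has $\Hm^p(\Lambda_P)>0$. We classify, in all semisimple groups at once, the Borel Anosov groups for which this measure is finite, as it is when $\Lambda_P$ is a Lipschitz submanifold. We do not assume that $\bd$ is a manifold.

\begin{theorem}\label{main}
Let $G$ be a connected semisimple real algebraic group and $\Gamma<G$ a Borel Anosov subgroup which is not virtually free. Suppose that $\Hm^p(\Lambda_P)<\infty$ for some proper parabolic subgroup $P$. Then $\Gamma$ is virtually isomorphic to a uniform lattice in a simple Lie group of real rank one.

If in addition $G$ is simple, $P$ is maximal and $\Gamma$ is Zariski dense, then either $\Lambda_P$ is a $C^1$ circle, or $G$ has rank one and $\Gamma$ is a uniform lattice of $G$.
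\end{theorem}

In this sense Hitchin groups have no analogue of higher dimension. It follows that both questions have a positive answer, in every dimension, for limit sets of finite measure.

\begin{corollary}\label{sld}
Let $\Gamma<\SL_d(\mathbb K)$ be Borel Anosov and not virtually free. Suppose that its limit set in $\mathsf{Gr}_k(\mathbb K^d)$ has finite $\Hm^p$-measure for some $1\leq k<d$.

\noindent\textup{(i)} If $\mathbb K=\R$, then $\Gamma$ is virtually a surface group.

\noindent\textup{(ii)} If $\mathbb K=\C$, then $\Gamma$ is virtually isomorphic to a uniform lattice of $\SL_2(\R)$, $\SL_2(\C)$ or $\mathsf{SU}(2,1)$. The last case does not occur if $d\geq4$ and the hypothesis holds for all $k$.
\end{corollary}

Every case occurs, by the irreducible representations of $\SL_2(\mathbb K)$ and the inclusion $\mathsf{SU}(2,1)<\SL_3(\C)$. Over $\R$ the Borel condition cannot be dropped. Groups dividing strictly convex domains are projective Anosov, their limit sets are $C^1$ spheres \cite{Benoist}, and they need not be isomorphic to lattices \cite{KapGT}. Our second theorem shows that in complex groups there are no Zariski dense examples of this kind, for any parabolic subgroup. Zariski density is always meant over $\R$.

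\begin{theorem}\label{complex}
Let $G$ be a complex simple Lie group of rank at least two and $\Gamma<G$ a Zariski dense $P$-Anosov subgroup which is not virtually free. Then $\Hm^p(\Lambda_P)=\infty$.
\end{theorem}

This applies in particular to Zariski dense projective Anosov subgroups of $\mathsf{Sp}_{2m}(\C)$, $m\geq2$.

Theorem \ref{main} also has a version in terms of critical exponents. The affinity exponent $\delta_P(\Gamma)$, recalled in \S\ref{proofs}, is the critical exponent which bounds the Hausdorff dimension of $\Lambda_P$ from above; see \cite{PSW}.

\begin{corollary}\label{exponent}
Let $\Gamma<G$ be Borel Anosov. Unless $\Gamma$ is virtually free or virtually isomorphic to a uniform lattice of rank one, $\delta_P(\Gamma)>\operatorname{vcd}(\Gamma)-1$ for every proper parabolic subgroup $P$.
\end{corollary}

In real hyperbolic space, rigidity of this type goes back to Bowen \cite{Bowen}, and in higher dimensions to Yue \cite{Yue}, Bonk--Kleiner \cite{BK}, Kapovich \cite{Kap} and Das--Simmons--Urba\'nski \cite{DSU}. In those settings the group acts conformally. In higher rank, Pozzetti--Sambarino--Wienhard \cite{PSW} studied Lipschitz limit sets by regarding Lebesgue measure as a Patterson--Sullivan measure, and Proposition \ref{key} builds on that idea. Related results for particular classes of representations are due to Zhang--Zimmer \cite{ZZ}, Farre--Pozzetti--Viaggi \cite{FPV}, Yao \cite{Yao} and Bogachev \cite{Bogachev}.

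The proof first shows that the limit set carries a rectifiable cycle whose tangent planes are sums of root spaces. If the simple root defining $P$ has multiplicity at least two, this is an elliptic condition, and we derive algebraic equations for the limit set. If the multiplicity is one, we construct a $C^1$ arc in the limit set and show by a monotonicity argument that it has interior.

We do not settle the two questions for limit sets of infinite measure. Nor do we replace the finiteness of $\Hm^p(\Lambda_P)$ by the weaker condition $\dim_H\Lambda_P=p$. Corollary \ref{exponent} does so whenever $\dim_H\Lambda_P=\delta_P(\Gamma)$, an equality proved for irreducible Anosov subgroups of $\SL_3(\R)$ in \cite{LPX}. By Corollary \ref{sld}, all the limit sets of a group as in the following question would have infinite area.

\begin{question}
Is the fundamental group of some closed hyperbolic $3$-manifold isomorphic to a Borel Anosov subgroup of $\SL_d(\R)$ for some $d$?
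\end{question}

\section{Background}\label{background}

We fix notation, recall what we need about Anosov subgroups and flat chains, and determine the tangent planes of a limit set of finite measure.

\subsection{Flag manifolds}
Fix a maximal compact subgroup $K<G$, a Cartan subspace $\fa$ and a system of positive restricted roots. Let $B=MAN$ and $B^-=MAN^-$ be the opposite minimal parabolic subgroups and $\kappa:G\to\fa^+$ the Cartan projection. For a parabolic subgroup $P\supset B$ with opposite $P^-$, write $L=P\cap P^-$. Let $U$ be the unipotent radical of $P^-$, with Lie algebra
$$\fu=\bigoplus_{\beta\in\Phi}\fg_{-\beta}.$$
We identify $\fu$ with $\fg/\mathfrak p$ and, by $Y\mapsto\exp(Y)P$, with the open cell $\cU\subset G/P$. The tangent bundle of $\cU$ is trivialized by left translations of $U$. We use the inner product on $\fg$ given by the Cartan involution and the induced $K$-invariant metric on $G/P$, and we embed $G/P$ isometrically in a Euclidean space.

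Until the proofs of the main theorems, $G$ is connected, simple and has trivial center, and $P$ is the maximal parabolic subgroup associated with a simple root $\alpha$. Thus $\Phi$ consists of the positive roots involving $\alpha$. Let $\fu_1\subset\fu$ be the sum of the $\fg_{-\beta}$ for which $\alpha$ has coefficient one in $\beta$. It generates $\fu$ and defines a $G$-invariant distribution on $G/P$.

\begin{observation}\label{roots}
Let $T\neq0$ be a $B$-invariant subspace of $\fg/\mathfrak p\cong\fu$. Then $T$ is a sum of root spaces, it contains $\fg_{-\alpha}$, and its orthogonal complement $T^\perp\subset\fu$ is $\Ad(B^-)$-invariant. If $\dim\fg_\alpha\geq2$, then every root space in $\fu_1$ has dimension at least two.
\end{observation}

\begin{proof}
The group $M$ acts irreducibly on each root space, by Kostant's transitivity theorem in rank one \cite{Kostant}. So $T$ is a sum of root spaces. Every $\beta\in\Phi$ is reached from $\alpha$ through a chain of roots by adding simple roots, so $N$-invariance gives $\fg_{-\alpha}\subset T$. The invariance of $T^\perp$ follows by taking adjoints.

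Suppose that $\alpha$ has coefficient one in $\beta$. Then $\beta$ is indivisible and is not longer than $\alpha$, so it is either conjugate to $\alpha$ or shorter. By $\mathfrak{sl}_2$-theory, the multiplicity of a short indivisible root is at least that of a long one.
\end{proof}

For such $T$, the orthogonal projection $\pi^T:\fu\to T$ is the quotient homomorphism $U\to U/\exp(T^\perp)$ in exponential coordinates. For $g\in G$ put
$$\pi^T_g=\pi^T\circ g^{-1}:g\,\cU\to T.$$
Replacing $g$ by an element of $gB^-$ composes $\pi_g^T$ with a diffeomorphism of $T$ of constant Jacobian.

\subsection{Anosov subgroups}
A finitely generated group $\Gamma<G$ is \emph{$P$-Anosov} if there are $c,C>0$ with $\beta(\kappa(\gamma))\geq c|\gamma|-C$ for all $\beta\in\Phi$ and $\gamma\in\Gamma$, where $|\gamma|$ is the word length. Then $\Gamma$ is word hyperbolic, and there are equivariant H\"older embeddings $\xi:\bd\to G/P$ and $\xi^-:\bd\to G/P^-$. We assume that $\Gamma$ is non-elementary and identify $\bd$ with $\Lambda=\Lambda_P=\xi(\bd)$, on which $\Gamma$ acts minimally. We use the following standard facts; see \cite{GW,KLP,GGKW,BPS}.

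\smallskip
\noindent(A1) If $gP^-=\xi^-(y)$, then $\Lambda\cap g\,\cU=\Lambda\smallsetminus\{y\}$.

\smallskip
\noindent(A2) Suppose that $\gamma_n\to x$ and $\gamma_n^{-1}\to y$. Let $\gamma_n=k_na_nl_n^{-1}$ be Cartan decompositions with $k_n\to k$ and $l_n\to l$. Then $kP=\xi(x)$, $lP^-=\xi^-(y)$, and $\Ad(a_n)\to0$ on $\fu$.

\smallskip
\noindent(A3) Let $\mathbb B(x,r)$ denote the balls of a visual metric on $\bd$. Given $x_n\to x$ and $r_n\to0$, after passing to a subsequence there are $\gamma_n\to x$ with $\gamma_n^{-1}\to y$ and the following properties for large $n$. For each $C>0$, the sets $\gamma_n^{-1}\mathbb B(x_n,Cr_n)$ contain a fixed non-empty open set and lie in a fixed compact subset of $\Lambda\smallsetminus\{y\}$. Every compact subset of $\Lambda\smallsetminus\{y\}$ is contained in these sets for some $C$.

\smallskip
In (A3) one takes $\gamma_n$ on a geodesic ray from the identity to $x_n$, at the depth corresponding to $r_n$.

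If $\Gamma$ is Borel Anosov, (A1) and (A2) also hold for its limit maps $\xi_B$ and $\xi_B^-$ into $G/B$ and $G/B^-$. For $x\neq y$, a \emph{frame at $(x,y)$} is an element $g\in G$ with $gB=\xi_B(x)$ and $gB^-=\xi_B^-(y)$. It is unique up to $MA$ and can be chosen to vary continuously near any pair.

\smallskip
\noindent(A4) Let $g$ be a frame at $(x,y)$. There are $\gamma_n\to x$ and frames $g_n$ at $\gamma_n^{-1}(x,y)$, converging to a frame $g'$ at some pair $(x',y')$, such that $\gamma_ng_n=gm_na_n\in gMA$ and $\beta(\log a_n)\to+\infty$ for every positive root $\beta$. There is a similar sequence $\gamma_n\to y$, for which $\beta(\log a_n)\to-\infty$ and $\gamma_n^{-1}$ converges to $x'$ on $\Lambda\smallsetminus\{y\}$.

\smallskip
Here one takes $\gamma_n$ along a geodesic joining $y$ to $x$. The signs are determined by (A2).

\subsection{Flat chains}
We use flat chains with coefficients in the compact normed group $\R/\mathbb Z$, for which we refer to \cite{Fleming,White,DPH}. A rectifiable $p$-chain $z$ is an oriented $p$-rectifiable set $R$ with a multiplicity $\theta:R\to\R/\mathbb Z$, and its mass measure is $\|z\|=|\theta|\,\Hm^p\res R$. Images and slices of rectifiable chains obey the area and coarea formulas.

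A $p$-chain $Z$ in $\R^p$ is a function with values in $\R/\mathbb Z$. If $F$ is its pointwise norm and $\partial Z$ has finite mass, then $F$ has bounded variation and
\begin{equation}\label{bv}
|DF|\leq\|\partial Z\|.
\end{equation}
For polyhedral chains this is the triangle inequality, and the general case follows by polyhedral approximation.

\begin{lemma}\label{cycle}
Let $X\subset\R^n$ be compact and $p\geq1$. If $\Hm^p(X)<\infty$ and $\check H^p(X;\mathbb Z)\neq0$, then $X$ supports a non-zero rectifiable $p$-cycle with coefficients in $\R/\mathbb Z$.
\end{lemma}

\begin{proof}
We may assume $n\geq p+2$. By Alexander and Pontryagin duality, there are a \v Cech class $\zeta\in\check H_p(X;\R/\mathbb Z)$ and an integral polyhedral cycle $w$ in $\R^n\smallsetminus X$ whose linking number $\lambda\in\R/\mathbb Z$ is non-zero.

The Federer--Fleming projection \cite[Prop. 3.1]{DS} is a continuous map $\phi_\varepsilon$ from $X$ to the $p$-skeleton of a grid of mesh $\varepsilon$. It moves points by at most $C\varepsilon$, and $\Hm^p(\phi_\varepsilon X)\leq C\Hm^p(X)$. The image of $\zeta$ is a cellular cycle $z_\varepsilon$, whose coefficient vanishes on each cell not contained in $\phi_\varepsilon X$. So the $z_\varepsilon$ have bounded mass, and for small $\varepsilon$ their linking number with $w$ is $\lambda$. By the compactness theorem \cite{Fleming}, a subsequence converges in the flat norm to a cycle $z$ of finite mass supported in $X$. It has finite size, so it is rectifiable \cite{White}.

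If $z=0$, then along this subsequence $z_\varepsilon=\partial Q_\varepsilon$ for polyhedral chains whose masses tend to zero. For almost every vector $v$ in a fixed small ball, the intersection number of $Q_\varepsilon$ with $w+v$ is $\lambda$. The integral of its norm over $v$ is at most a constant times the mass of $Q_\varepsilon$. This is a contradiction.
\end{proof}

We also need a standard regularity statement for elliptic differential inclusions; compare \cite{Sverak}.

\begin{lemma}\label{elliptic}
Let $\mathcal K$ be a smooth submanifold of $\operatorname{Hom}(\R^j,\R^m)$ whose tangent space at $A_0$ contains no map of rank one. There is $\varepsilon>0$ such that every Lipschitz map $\Psi$ on an open subset of $\R^j$ with $D\Psi\in\mathcal K$ and $|D\Psi-A_0|<\varepsilon$ almost everywhere is $C^\infty$.
\end{lemma}

\begin{proof}
Near $A_0$ write $\mathcal K=\{F=0\}$, where $DF(A_0)$ is the orthogonal projection $Q$ onto the normal space. By hypothesis $Q$ satisfies the Legendre--Hadamard condition. The difference quotients $v$ of $\Psi$ are uniformly bounded and satisfy $\mathcal A\,Dv=0$, hence $\operatorname{div}(\mathcal A\,Dv)=0$, with $\|\mathcal A-Q\|_\infty=O(\varepsilon)$. For small $\varepsilon$, Campanato's perturbation argument gives a uniform interior H\"older bound for $v$. Thus $D\Psi$ is H\"older continuous, and the Schauder estimates give smoothness; see \cite[Ch. 5]{GM}.
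\end{proof}

\subsection{Tangent planes}\label{standing}
From now until the proofs of the main theorems we assume the following:
\begin{center}
\emph{$\Gamma<G$ is Zariski dense and $P$-Anosov, $p\geq1$, and $\Hm^p(\Lambda)<\infty$.}
\end{center}
Bestvina--Mess \cite{BM} showed that $\check H^p(\bd;\mathbb Z)\neq0$. We fix a non-zero cycle $z$ in $\Lambda$ given by Lemma \ref{cycle}, with multiplicity $\theta$.

Let $R$ be the rectifiable part of $\Lambda$, which we take to be a $\Gamma$-invariant Borel set, and let $\mu=\Hm^p\res R$. This measure is finite and quasi-invariant. It is non-zero because $z\neq0$, so it has full support. Let $T_x$ be the approximate tangent plane of $R$ at $x$. For $x\in R\cap g\,\cU$, let $\tau_g(x)\in\wedge^p\fu$ be the image under $g^{-1}$ of a unit $p$-vector of $T_x$, in our trivialization. Its sign will not matter.

\begin{lemma}\label{zariski}
There is a $P$-submodule $W\subset\wedge^p(\fg/\mathfrak p)$ such that the following hold for every $g\in G$ and every non-empty open subset $O\subset\Lambda\cap g\,\cU$.

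\noindent\textup{(i)} We have $\tau_g\in W$ almost everywhere, and no non-zero linear form on $W$ annihilates $\tau_g$ almost everywhere on $O$.

\noindent\textup{(ii)} The set $O$ is not contained in a $C^\infty$ submanifold of positive codimension.
\end{lemma}

\begin{proof}
For a non-empty open $O\subset\Lambda$, let $\mathcal Z(O)$ be the smallest Zariski closed subset of the bundle of tangent $p$-planes of $G/P$ which contains $T_x$ for almost every $x\in O$. Choose $O_0$ for which $\mathcal Z=\mathcal Z(O_0)$ is minimal. Then $\mathcal Z(O)=\gamma\mathcal Z$ whenever $O\subset\gamma O_0$. Finitely many translates of $O_0$ cover $\Lambda$, so the orbit $\Gamma\mathcal Z$ is finite. By Zariski density $\mathcal Z$ is $G$-invariant, and therefore $\mathcal Z(O)=\mathcal Z$ for every $O$.

Let $W$ be the span of the $p$-vectors of the planes of $\mathcal Z$ at the base point. Then (i) follows. It also follows that every $O$ is Zariski dense in $G/P$.

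For (ii) we use a familiar rescaling argument; compare \cite{Winter}. Choose $\gamma\in\Gamma$ with attracting point in $O$. In the chart determined by its two fixed points, $\gamma$ is a linear map $S$ of spectral radius less than one. Suppose that a smooth function $f$ with $df(0)\neq0$ vanishes on $\Lambda$ near $0$, and let $f_j$ be its Taylor polynomial of degree $j$. By considering linear terms we get $\|f_j\circ S^n\|\geq c\|S^{-1}\|^{-n}$. On the other hand, $(f-f_j)\circ S^n=O(\|S^n\|^{j+1})$ on bounded sets. So for large $j$, a subsequence of $f\circ S^n/\|f_j\circ S^n\|$ converges to a non-zero polynomial vanishing on an open subset of $\Lambda$. This is impossible.
\end{proof}

Let $T$ be a $B$-invariant $p$-plane with unit $p$-vector $v_T$. Since $\pi^T$ is a homomorphism, the Jacobian of $\pi^T_g$ on $R$ is
$$J^T_g(x)=|\langle\tau_g(x),v_T\rangle|.$$
We call $g$ \emph{good for $T$} if Lebesgue almost every point of $T$ has at most one preimage in $R\cap g\,\cU$ under $\pi_g^T$. By the area formula and inner regularity, this is equivalent to
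\begin{equation}\label{good}
\int_EJ^T_g\,d\mu\leq\operatorname{Leb}\big(\pi^T_g(E)\big)\qquad\text{for all compact }E\subset\Lambda\cap g\,\cU.
\end{equation}
The left side is continuous in $g$ and the right side is upper semicontinuous. So the good elements form a closed set. It is invariant under $\Gamma$ on the left and under $B^-$ on the right.

\begin{proposition}\label{key}
For $\mu$-almost every $x$ there are a $B$-invariant $p$-plane $T$ and $k\in K$ such that $kP=x$ and $T_x=kT$. Moreover, $v_T\in W$ and some element of $G$ is good for $T$. If $\Gamma$ is Borel Anosov, one can take $kB=\xi_B(x)$, and every frame is good for $T$.
\end{proposition}

\begin{proof}
Let $\gamma_n=k_na_nl_n^{-1}$ be as in (A2). Let $t_n$ be the norm of $a_n$ on $W$ and put $D_n=t_n^{-1}a_n|_W$. After passing to a subsequence, $D_n\to D\neq0$. Let $E$ be a Borel set which is relatively compact in $\Lambda\smallsetminus\{y\}$. The sets $a_nl_n^{-1}E$ shrink to the base point, so the Jacobian of $\gamma_n$ on $E\cap R$ is $(1+o(1))\,t_n|D_n\tau_{l_n}|$, uniformly. Hence
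\begin{equation}\label{shadow}
t_n^{-1}\mu(\gamma_nE)\longrightarrow\int_E|D\tau_l|\,d\mu.
\end{equation}
By Lemma \ref{zariski}, the limit is positive if $E$ has interior. By (A3), there is then no sequence with $r_n\to0$ and $\mu(\mathbb B(x_n,2r_n))/\mu(\mathbb B(x_n,r_n))\to\infty$. Thus $\mu$ is doubling for the visual metric, and the Lebesgue density theorem holds for visual balls \cite[Ch. 1]{Heinonen}.

It follows that almost every $x$ is a density point, in this sense, of $S\cap R$ for some $p$-dimensional $C^1$ submanifold $S\ni x$ with $T_xS=T_x$. Apply (A3) with $x_n=x$, and keep the notation above. For compact $E\subset\Lambda\smallsetminus\{y\}$ put $E_n=E\smallsetminus\gamma_n^{-1}S$. By (A3) and \eqref{shadow} we have $\mu(\gamma_nE_n)=o(t_n)$, and so
\begin{equation}\label{small}
\int_{E_n}|D_n\tau_{l_n}|\,d\mu\longrightarrow0.
\end{equation}
Set $T=k^{-1}T_x$. Almost everywhere on $E\smallsetminus E_n$, the line of $D_n\tau_{l_n}$ is uniformly close to $\R v_T$, because $S$ is $C^1$ and $\gamma_nE$ shrinks to $x$. With \eqref{small}, this gives $D\tau_l\in\R v_T$ almost everywhere. By Lemma \ref{zariski}, $D(W)=\R v_T$.

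The operator $D$ is a non-negative scalar on each $\fa$-weight space of $W$. Hence $\R v_T$ is an entire weight space $W_\chi$, and $D$ is the orthogonal projection onto it. In particular, $\R v_T$ is $MA$-invariant. For a positive root $\beta$, the eigenvalue of $D_n$ on $W_{\chi+\beta}$ is at least its eigenvalue on $W_\chi$. Since $D$ has rank one, $W_{\chi+\beta}=0$. So $N$ fixes $v_T$, and $T$ is $B$-invariant.

For large $n$, the map $\pi^T_{k_n}$ is injective on a fixed neighborhood of $x$ in $S$. Since
$$\pi^T_{k_n}\circ\gamma_n=\Ad(a_n)\circ\pi^T_{l_n},$$
the map $\pi^T_{l_n}$ is injective on $E\smallsetminus E_n$. The area formula and \eqref{small} give
$$\int_EJ^T_{l_n}\,d\mu\leq\operatorname{Leb}\big(\pi^T_{l_n}(E)\big)+o(1).$$
In the limit we obtain \eqref{good} for $g=l$, so $l$ is good for $T$.

If $\Gamma$ is Borel Anosov, then $kB=\xi_B(x)$ and $lB^-=\xi_B^-(y)$. Since $\Gamma y$ is dense, every frame is good for $T$.
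\end{proof}

We call $T$ a \emph{type} of $x$. There are finitely many types, by Observation \ref{roots}.

Suppose that $\Gamma$ is Borel Anosov. Then the condition $kB=\xi_B(x)$ determines the type, and the type is $\Gamma$-invariant. If $gB^-=\xi_B^-(y)$ and $x\neq y$, write $g^{-1}\xi_B(x)=u\,n(x)B$ with $u\in U$ and $n(x)\in N^-\cap L$. The element $n(x)$ depends continuously on $x$. At a point of type $T$,
\begin{equation}\label{borelplane}
\tau_g(x)\ \text{ is a $p$-vector of the plane }\ \Ad(n(x))T.
\end{equation}
In particular, on the points of type $T$ in a compact subset of $\Lambda\smallsetminus\{y\}$, the Jacobian $J_g^T$ is bounded away from zero.

We close this section by showing that, on some open set, the cycle $z$ is almost everywhere a graph.

\begin{lemma}\label{graph}
Let $g$ be good for $T$ and write $\pi=\pi_g^T$. Let $x_0\in g\,\cU$ lie in the support of the measure $J_g^T\|z\|$. Then there are an arbitrarily small ball $V$ about $x_0$, an open ball $\Omega\subset T$ disjoint from $\pi(\Lambda\cap\partial V)$, and $c>0$, with the following property. Almost every $w\in\Omega$ has a unique preimage $h(w)\in R\cap V$, and $|\theta(h(w))|=c$.
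\end{lemma}

\begin{proof}
Choose the radius so that $\partial(z\res V)$ has finite mass and $\Hm^p(\Lambda\cap\partial V)=0$. Let $F$ be the pointwise norm of $\pi_\#(z\res V)$. Since $g$ is good, for almost every $w$ the number $F(w)$ is the value of $|\theta|$ at the preimage of $w$ in $R\cap V$, or zero if there is none. Thus $\int F=\int_VJ_g^T\,d\|z\|>0$. By \eqref{bv}, $F$ is locally constant off the compact null set $\pi(\Lambda\cap\partial V)$.
\end{proof}

In this situation $O=\Lambda\cap V\cap\pi^{-1}(\Omega)$ is a non-empty open subset of $\Lambda$. By the area formula, $x=h(\pi(x))$ and $|\theta(x)|=c$ for $J_g^T\mu$-almost every $x\in O$.

\section{Proofs}\label{proofs}

The next three propositions are stated under the assumptions of \S\ref{standing}. We begin with the case $\dim\fg_\alpha=1$. Identify $\fg_{-\alpha}$ with $\R$ and put $u_g=\pi_g^{\fg_{-\alpha}}$. This function is one of the coordinates of every $\pi_g^T$, and $u_g(x)=0$ if $g$ is a frame at $(x,y)$.

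\begin{proposition}\label{signs}
Suppose that $\Gamma$ is Borel Anosov and $\dim\fg_\alpha=1$. For every frame $g$ at a pair $(x,y)$, the function $u_g$ takes both signs on $\Lambda\smallsetminus\{y\}$.
\end{proposition}

\begin{proof}
Suppose that $u_g\geq0$ on $\Lambda\smallsetminus\{y\}$; the other case is identical. We will obtain incompatible bounds for the mass of $z$ in the region $\{u_g<\varepsilon\}$.

Choose a type $T_0$ whose points have positive $\|z\|$-measure, and let $\mu_0$ be the restriction of $\mu$ to these points. It is quasi-invariant, so it has full support. By Lemma \ref{graph} and \eqref{borelplane}, we have $\|z\|\geq c\mu_0$ on some non-empty open $O\subset\Lambda$. After translating $g$ by an element of $\Gamma$, we may assume that $x\in O$.

Let $V_r\subset g\,\cU$ be the ball of radius $r$ about $x$ in the chart. For $\varepsilon>0$ put
$$m_\varepsilon(r)=\|z\|\big(V_r\cap\{u_g<\varepsilon\}\big).$$
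For almost every $r\in[1,2]$, slicing shows that the mass of $\partial(z\res V_r)$ in $\{u_g<\varepsilon\}$ is at most $Cm_\varepsilon'(r)$. Here and below the constants do not depend on $r$ or $\varepsilon$.

For a type $T$, let $F_T$ be the pointwise norm of $(\pi^T_g)_\#(z\res V_r)$, and let $u$ be the $\fg_{-\alpha}$-coordinate on $T$. The function $F_T$ vanishes on $\{u<0\}$. We use first that $g$ is good, then integrate along lines in the $u$-direction, and finally apply \eqref{bv}:
$$\int_{V_r\cap\{u_g<\varepsilon\}}J^T_g\,d\|z\|=\int_{\{u<\varepsilon\}}F_T\leq\varepsilon\,|DF_T|(\{u<\varepsilon\})\leq C\varepsilon\,m_\varepsilon'(r).$$
By \eqref{borelplane}, the sum of the $J_g^T$ over all types is bounded away from zero almost everywhere on $V_2$. Therefore $m_\varepsilon(r)\leq C\varepsilon\,m_\varepsilon'(r)$ for almost every $r\in[1,2]$. Since $m_\varepsilon$ is non-decreasing and bounded by the mass of $z$, we obtain
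\begin{equation}\label{decay}
m_\varepsilon(1)\leq Ce^{-1/(C\varepsilon)}.
\end{equation}

For the lower bound, let $\gamma_n$ be the element of length $n$ on a geodesic ray from the identity to $x$. For a small fixed $\delta$, the sets $\gamma_n\mathbb B(\gamma_n^{-1}x,\delta)$ shrink to $x$ exponentially fast in the visual metric, and hence in $G/P$. Their $\mu_0$-measures are at least $ce^{-Cn}$, because $\mu_0$ has full support and the generators of $\Gamma$ act by bi-Lipschitz maps. One of them lies in $O\cap V_1\cap\{u_g<\varepsilon\}$, with $n=O(\log(1/\varepsilon))$. Thus $m_\varepsilon(1)\geq\varepsilon^C$ for small $\varepsilon$, which contradicts \eqref{decay}.
\end{proof}

\begin{proposition}\label{circle}
If $\Gamma$ is Borel Anosov and $\dim\fg_\alpha=1$, then $\Lambda$ is a $C^1$ circle.
\end{proposition}

\begin{proof}
The line $\fg_{-\alpha}\subset\fg/\mathfrak p$ is $B$-invariant, so $\xi_B$ defines a continuous $\Gamma$-invariant line field $X$ along $\Lambda$. If $g$ is a frame at $(x,y)$, then $du_g$ is non-zero on $X$ at every point of $\Lambda\smallsetminus\{y\}$, as in \eqref{borelplane}.

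We first construct an arc tangent to $X$. Fix $x$ and a frame $g$ at $(x,y)$, and take $\gamma_n\to x$ as in (A4). Let $q\in\Lambda\smallsetminus\{y'\}$. In the chart of $g$, the point $\gamma_nq$ is $\Ad(m_na_n)(g_n^{-1}q)$. For $\beta\in\Phi\smallsetminus\{\alpha\}$, the difference $\beta-\alpha$ is a non-zero sum of simple roots, so $(\beta-\alpha)(\log a_n)\to+\infty$. After passing to a subsequence,
$$e^{\alpha(\log a_n)}\,g^{-1}\gamma_nq\longrightarrow\pm u_{g'}(q)\in\fg_{-\alpha},$$
with a sign independent of $q$. By Proposition \ref{signs}, both directions of $X(x)$ belong to the contingent cone of $\Lambda$ at $x$. This holds for every $x$. By Nagumo's viability theorem \cite[Ch. 4]{AC}, a continuous vector field on a locally closed set with values in its contingent cones has local integral curves in that set. So there is an embedded $C^1$ arc $c:[-1,1]\to\Lambda$ tangent to $X$.

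Now let $y=c(0)$ and let $g$ be a frame at some pair $(x,y)$. We claim that $u_g$ is unbounded on $c((0,1])$. Take $\gamma_n\to y$ as in (A4). The arcs $\gamma_n^{-1}c([0,1])$ are tangent to $X$, and their endpoints converge to the distinct points $y'$ and $x'$. So they contain subarcs of length bounded below which lie in a fixed compact subset of $\Lambda\smallsetminus\{y'\}$. On that set the derivatives of the $u_{g_n}$ along $X$ are bounded away from zero. Hence the oscillation of $u_{g_n}$ on the $n$-th subarc is bounded below. Since
$$u_g\circ\gamma_n=\pm e^{-\alpha(\log a_n)}u_{g_n}\qquad\text{and}\qquad e^{-\alpha(\log a_n)}\to\infty,$$
the claim follows.

Suppose that $y$ is a limit of points $y_j\in\Lambda$ which do not lie on the arc. Choose frames $g_j\to g$ at $(x,y_j)$. The function $u_{g_j}\circ c$ is defined on all of $[-1,1]$ and its derivative does not vanish. So its values lie between those at $\pm1$, which converge as $j\to\infty$. In the limit, $u_g\circ c$ is bounded on $(0,1]$. This contradicts the claim.

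Thus $\Lambda$ coincides with the arc near $y$. By minimality, $\Lambda$ is a compact $C^1$ manifold of dimension one. A Gromov boundary with finitely many components and more than two points is connected, so $\Lambda$ is a circle.
\end{proof}

We turn to roots of higher multiplicity.

\begin{proposition}\label{higher}
Suppose that $\dim\fg_\alpha\geq2$, and that either $\Gamma$ is Borel Anosov or $G$ is complex. Then $G$ has rank one and $\Gamma$ is a uniform lattice.
\end{proposition}

\begin{proof}
Let $T$ be a type whose points have positive $\|z\|$-measure. Put $T_1=T\cap\fu_1$ and $Q=T^\perp\cap\fu_1$. We first show that $Q=0$. Suppose that $Q\neq0$.

Let $g_0$ be good for $T$. For $x$ of type $T$, the conditions $x\in g\,\cU$ and $J^T_g(x)\neq0$ define a non-empty Zariski open set of elements $g$, which meets the countable set $\Gamma g_0$. So there is a good $g$ for which $J_g^T\|z\|\neq0$. In the Borel case we take $g$ to be a frame, as we may by \eqref{borelplane}.

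Write $\pi=\pi_g^T$ and $J=J_g^T$, and take $x_0,V,\Omega,c,h,O$ as in Lemma \ref{graph}. Let $\psi:g\,\cU\to Q$ be the $Q$-component in the chart, and define
$$\Psi=\psi\circ h:\Omega\to Q.$$
We will show that $\Psi$ is smooth.

\smallskip
\noindent\emph{Tangent planes.} Almost every tangent plane, read in our trivialization, lies in the $L$-orbit of a $B$-invariant plane. By the Bruhat decomposition of $L$, it has the form $\Ad(n)T'$, where $n\in N^-\cap L$ and $T'$ is a sum of root spaces. The kernels of $d\pi$ and $d(\pi,\psi)$ are $T^\perp$ and $T^\perp\cap\fu_1^\perp$, and $\Ad(n)$ preserves both. So the ranks of these two maps on the plane differ by $\dim(T'\cap Q)$. By Observation \ref{roots}, this number is not one. Hence, for each real coordinate $\psi_i$ of $\psi$,
\begin{equation}\label{rank}
\text{the $p$-dimensional Jacobian $\widetilde J$ of $(\pi,\psi_i)$ on $R$ vanishes wherever $J$ does.}
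\end{equation}
Indeed, otherwise $d\pi$ would have rank $p-1$ and $d(\pi,\psi)$ would have rank $p$.

Where $J\neq0$ we have $T'=T$. The projection of the tangent plane to $\fu_1$ is then $\Ad(n)T_1$, which is the graph of a linear map $A(n):T_1\to Q$. So at almost every point of $\Omega$, the approximate differential of $\Psi$ is the projection $T\to T_1$ followed by such a map $A(n)$.

\smallskip
\noindent\emph{Sobolev regularity.} Put $z_V=z\res V$. On $\Omega$, the pointwise norm of $\pi_\#(z_V\res\{\psi_i<t\})$ is $c$ times the indicator function of $\{\Psi_i<t\}$. For almost every $t$, the boundary of this chain in $\Omega$ is the image of the slice of $z_V$ by $\psi_i=t$. We apply \eqref{bv}, integrate in $t$, and use the coarea formula on both sides. This shows that the bounded function $\Psi_i$ has bounded variation and that
$$c\,|D\Psi_i|\leq\pi_*\big(\widetilde J\,\|z_V\|\big)\qquad\text{on }\Omega.$$
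By \eqref{rank} and the area formula, the right side is absolutely continuous with respect to Lebesgue measure. Thus $\Psi\in W^{1,1}(\Omega)$, and its weak differential is its approximate differential. In particular, $\Psi$ depends only on the $T_1$-variable, and almost everywhere
$$D\Psi\in\mathcal K:=\{A(n):n\in N^-\cap L\}\subset\operatorname{Hom}(T_1,Q).$$

\smallskip
\noindent\emph{Smoothness.} If $G$ is complex, then $\mathcal K$ consists of complex linear maps. So $\Psi$ is a weak solution of the Cauchy--Riemann equations and is smooth.

Suppose instead that $\Gamma$ is Borel Anosov. The set $\mathcal K$ is an orbit of a unipotent group in an affine chart of a Grassmannian, so it is a smooth submanifold. We claim that it has no tangent vector of rank one. By homogeneity it suffices to check this at $0$, where the tangent vectors are the maps $T_1\to\fu_1/T_1$ induced by $\operatorname{ad}Y$, for $Y$ in the Lie algebra of $N^-\cap L$. The tangent lines of rank one form a closed $A$-invariant set. If this set is non-empty, it contains an eigenline of $A$, so we may assume that $Y$ lies in a root space $\fg_{-\delta}$. Then for some $\beta$ we have $\fg_{-\beta}\subset T_1$ and $0\neq\fg_{-\beta-\delta}\subset Q$. By $\mathfrak{sl}_2$-theory, $\operatorname{ad}Y:\fg_{-\beta}\to\fg_{-\beta-\delta}$ is injective or surjective. Its rank is at least two by Observation \ref{roots}, and the claim follows.

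By \eqref{borelplane}, we can choose $V$ so small that $D\Psi$ is uniformly as close to $A(n(x_0))$ as we wish. Then $\Psi$ is Lipschitz, and it is smooth by Lemma \ref{elliptic}.

\smallskip
\noindent\emph{Conclusion.} The equation $\psi=\Psi\circ\pi$ holds $J\mu$-almost everywhere on $O$. Since $v_T\in W$, this measure has full support in $O$ by Lemma \ref{zariski}(i). So the equation holds on all of $O$, which contradicts Lemma \ref{zariski}(ii). Therefore $Q=0$.

We have shown that $\|z\|$-almost every tangent plane contains the invariant distribution defined by $\fu_1$. Let $Y$ be a smooth vector field in this distribution and $\phi_t$ its flow. The map $(s,x)\mapsto\phi_s(x)$ has vanishing $(p+1)$-dimensional Jacobian on the chain $[0,t]\times z$. By the homotopy formula, $(\phi_t)_\#z=z$. The distribution is bracket generating, so by the Chow--Rashevskii theorem the support of $z$ is all of $G/P$.

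Hence $\Lambda=G/P$, and by (A1) the complement of the open cell is a single point. By the Bruhat decomposition, the Weyl orbit of the fundamental weight of $\alpha$ has two elements, so $G$ has rank one. Then $\Gamma$ is convex cocompact with full limit set, so it is a uniform lattice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
Suppose that $\Hm^p(\Lambda_P)<\infty$. Projections between flag manifolds are Lipschitz, so we may assume that $P$ is maximal. We may also pass to the adjoint group. Every restricted root has multiplicity two, so Proposition \ref{higher} shows that $G$ has rank one. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The second assertion follows from Propositions \ref{circle} and \ref{higher}, after passing to a finite index subgroup of $\Gamma$ and to the adjoint group. A hyperbolic group whose boundary is a circle is virtually a surface group \cite{Gabai,CJ}. So it remains to reduce the first assertion to the second.

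We may assume that $\Gamma$ is torsion-free and that its Zariski closure is connected. Let $H$ be a Levi factor of this closure and $\rho:\Gamma\to H$ the projection. Then $\rho$ is the semisimplification of the inclusion. It has Zariski dense image in $H$ and is Borel Anosov in $G$ \cite{GGKW}. Choose a Cartan decomposition of $H$ compatible with that of $G$, with Cartan subspace $\fa_H\subset\fa$. The restricted roots of $H$ are restrictions of roots of $G$. So the projection of $\rho$ to any non-compact adjoint simple factor $H_1$ of $H$ is Borel Anosov, and in particular faithful.

Embed $G/P$ as the orbit of the highest weight line in the projective space of an irreducible proximal real representation of $G$. In this representation $\Gamma$ is projective Anosov. Let $E$ be the span of its limit lines, and let $E_0$ be the intersection of $E$ with all its limit hyperplanes. By transversality, no limit line lies in $E_0$. So projection defines a Lipschitz equivariant map $\Lambda_P\to\mathbb P(E/E_0)$, and this map is injective.

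A $\Gamma$-invariant subspace which is not contained in every limit hyperplane contains an attracting line, and hence contains $E$. Thus $E/E_0$ is an irreducible proximal module, and the action on it factors through $H$. It follows that $\Gamma$ has a unique minimal set in $\mathbb P(E/E_0)$. This set is the image of $\Lambda_P$, and it lies in the orbit of the highest weight line, which is a flag manifold of $H$.

Let $H_1$ be any simple factor acting non-trivially on this flag manifold; at least one exists. Projecting further gives a Lipschitz equivariant map from $\Lambda_P$ to $H_1/P_1$, for some maximal parabolic subgroup $P_1$. Its image is minimal, so by Zariski density it is the limit set. That limit set therefore has finite $\Hm^p$-measure. By the second assertion, either $\Gamma$ is virtually a surface group, or $H_1$ has rank one and $\Gamma$ embeds in it as a uniform lattice.
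\end{proof}

\begin{proof}[Proof of Corollary \ref{sld}]
Keep the notation of the preceding proof, and suppose that $\Gamma$ is not virtually a surface group. The subspace $\fa_H$ contains a regular element of $\fa$, so its centralizer in $H$ lies in the diagonal subgroup of $\SL_d(\mathbb K)$. Hence the compact part $\mathfrak m_1$ of the centralizer of a Cartan subspace of $H_1$ is zero if $\mathbb K=\R$, and abelian if $\mathbb K=\C$. In rank one, $\mathfrak m_1$ is zero only for $\mathfrak{sl}_2(\R)$, and abelian only for $\mathfrak{sl}_2(\R)$, $\mathfrak{sl}_2(\C)$ and $\mathfrak{su}(2,1)$. This proves (i) and the first part of (ii). The same argument shows that $H$ has no compact simple factor.

Now suppose that $\mathbb K=\C$, that $p=3$, and that the hypothesis holds for every $k$. Order the $\fa_H$-weights $\lambda_1,\ldots,\lambda_d$ of $\C^d$ by decreasing value on the Jordan projection of a non-trivial element of $\rho(\Gamma)$. The module $E/E_0$ attached to $\mathsf{Gr}_k(\C^d)$ has a positive multiple of $\lambda_1+\cdots+\lambda_k$ as a weight. These sums span $\fa_H^*$, so each simple factor of $H$ acts non-trivially on one of the modules. Each factor is therefore $\mathsf{PU}(2,1)$ and contains $\Gamma$ as a lattice. By Mostow rigidity and Zariski density, there is only one factor.

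A non-trivial element of $\rho([\Gamma,\Gamma])$ has eigenvalues of distinct moduli. So a Cartan subspace of $\mathfrak{su}(2,1)$ has simple spectrum on $\C^d$. The only irreducible modules with this property are the trivial module, $\C^3$ and its dual. Each of them has the weight zero, so $d\leq3$.
\end{proof}

Before the last proof we recall the affinity exponent. For $\gamma\in\Gamma$, let $s_1\geq\cdots\geq s_m$ be the numbers $e^{-\beta(\kappa(\gamma))}$, $\beta\in\Phi$, each repeated $\dim\fg_\beta$ times. For an integer $0\leq j<m$ and $j\leq t\leq j+1$, put $\varphi^t(\gamma)=s_1\cdots s_js_{j+1}^{t-j}$. For $t\geq m$, put $\varphi^t(\gamma)=(s_1\cdots s_m)^{t/m}$. Then
$$\delta_P(\Gamma)=\inf\Big\{t:\sum_{\gamma\in\Gamma}\varphi^t(\gamma)<\infty\Big\}.$$

\begin{proof}[Proof of Corollary \ref{exponent}]
Suppose that $p\geq1$ and $\delta_P(\Gamma)\leq p$. By Theorem \ref{main}, it suffices to show that $\Hm^p(\Lambda_P)<\infty$.

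We use the covering from \cite{PSW}. For each $n$, the shadows of the elements of length $n$ cover $\Lambda_P$. By (A1) and (A2), for large $n$ the shadow of $\gamma$ lies in a $K$-translate of a box in $\cU$ with sides $Cs_1,\ldots,Cs_m$. This box is covered by $O(s_1\cdots s_p/s_p^{\,p})$ balls of radius $s_p$. Therefore
$$\Hm^p(\Lambda_P)\leq C\liminf_{n\to\infty}\sum_\chi Z_n(\chi),\qquad Z_n(\chi)=\sum_{|\gamma|=n}e^{-\chi(\kappa(\gamma))}.$$
Here $\chi$ runs over the sums of $p$ roots from $\Phi$ in which each $\beta$ is used at most $\dim\fg_\beta$ times.

Since $\Gamma$ is non-elementary hyperbolic, there is a finite set $F\subset\Gamma$ such that for all $\gamma,\eta\in\Gamma$, some $f\in F$ satisfies $|\gamma f\eta|\geq|\gamma|+|\eta|$. For fixed $|\gamma|$ and $|\eta|$, the product $\gamma f\eta$ determines $(\gamma,\eta)$ up to boundedly many choices. Since $\Gamma$ is Borel Anosov, $\kappa$ is additive along geodesics up to a bounded error \cite{BPS}, and so $\kappa(\gamma f\eta)=\kappa(\gamma)+\kappa(\eta)+O(1)$. Together with the bound $Z_{n+1}\leq CZ_n$, this gives a constant $C_0$ such that $Z_nZ_{n'}\leq C_0Z_{n+n'}$ for all $n,n'$.

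If $Z_n(\chi)>C_0$ for some $n$, then $Z_{jn}(\chi)$ grows exponentially in $j$. As $\varphi^{p+\varepsilon}(\gamma)\geq e^{-\chi(\kappa(\gamma))-C\varepsilon|\gamma|}$, this would give $\delta_P(\Gamma)>p$. So all the $Z_n(\chi)$ are bounded, and $\Hm^p(\Lambda_P)<\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} J.-P. Aubin and A. Cellina, \emph{Differential inclusions}, Springer, 1984.

\bibitem{Benoist} Y. Benoist, \emph{Convexes divisibles I}, in Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004.

\bibitem{BM} M. Bestvina and G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

\bibitem{Bogachev} N. Bogachev, \emph{$C^1$-rigidity of $\mathbb H^{p,q}$-convex cocompact representations of Gromov hyperbolic groups}, arXiv:2611.03539.

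\bibitem{BK} M. Bonk and B. Kleiner, \emph{Rigidity for quasi-M\"obius group actions}, J. Differential Geom. 61 (2002).

\bibitem{Bowen} R. Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES 50 (1979).

\bibitem{CT} R. Canary and K. Tsouvalas, \emph{Topological restrictions on Anosov representations}, J. Topol. 13 (2020).

\bibitem{CJ} A. Casson and D. Jungreis, \emph{Convergence groups and Seifert fibered $3$-manifolds}, Invent. Math. 118 (1994).

\bibitem{DSU} T. Das, D. Simmons and M. Urba\'nski, \emph{Dimension rigidity in conformal structures}, Adv. Math. 308 (2017).

\bibitem{DS} G. David and S. Semmes, \emph{Uniform rectifiability and quasiminimizing sets of arbitrary codimension}, Mem. Amer. Math. Soc. 144 (2000).

\bibitem{DPH} T. De Pauw and R. Hardt, \emph{Rectifiable and flat $G$ chains in a metric space}, Amer. J. Math. 134 (2012).

\bibitem{Dey} S. Dey, \emph{On Borel Anosov subgroups of $\mathrm{SL}(d,\mathbb R)$}, arXiv:2208.02109.

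\bibitem{DGR} S. Dey, Z. Greenberg and J. M. Riestenberg, \emph{Restrictions on Anosov subgroups of $\mathrm{Sp}(2n,\mathbb R)$}, arXiv:2304.13564.

\bibitem{ER} P. Evans and J. M. Riestenberg, \emph{Transverse spheres in flag manifolds}, preprint, 2025.

\bibitem{FPV} J. Farre, M. B. Pozzetti and G. Viaggi, \emph{Topological and geometric restrictions on hyperconvex representations}, preprint, 2024.

\bibitem{Fleming} W. Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. 121 (1966).

\bibitem{Gabai} D. Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136 (1992).

\bibitem{GM} M. Giaquinta and L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard, \emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017).

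\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem{Heinonen} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

\bibitem{KapGT} M. Kapovich, \emph{Convex projective structures on Gromov--Thurston manifolds}, Geom. Topol. 11 (2007).

\bibitem{Kap} M. Kapovich, \emph{Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009).

\bibitem{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017).

\bibitem{KN} F. Kassel and A. Nolte, \emph{Topological aspects of Anosov representations}, arXiv:2612.51195.

\bibitem{Kostant} B. Kostant, \emph{On the existence and irreducibility of certain series of representations}, in Lie groups and their representations, Halsted, 1975.

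\bibitem{Labourie} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem{LPX} J. Li, W. Pan and D. Xu, \emph{On the dimension of limit sets on $\mathbb P(\mathbb R^3)$ via stationary measures: the theory and applications}, arXiv:2311.10265.

\bibitem{PSW} M. B. Pozzetti, A. Sambarino and A. Wienhard, \emph{Anosov representations with Lipschitz limit set}, Geom. Topol. 27 (2023).

\bibitem{PT} M. B. Pozzetti and K. Tsouvalas, \emph{On projective Anosov subgroups of symplectic groups}, arXiv preprint, 2023.

\bibitem{Sverak} V. \v Sver\'ak, \emph{On Tartar's conjecture}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).

\bibitem{Tso} K. Tsouvalas, \emph{On Borel Anosov representations in even dimensions}, Comment. Math. Helv. 95 (2020).

\bibitem{White} B. White, \emph{Rectifiability of flat chains}, Ann. of Math. 150 (1999).

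\bibitem{Winter} D. Winter, \emph{Mixing of frame flow for rank one locally symmetric spaces and measure classification}, Israel J. Math. 210 (2015).

\bibitem{Yao} Z. Yao, \emph{Hausdorff dimension of Anosov subgroups' limit sets with special self-affine complexity}, arXiv:2604.18365.

\bibitem{Yue} C. Yue, \emph{Dimension and rigidity of quasi-Fuchsian representations}, Ann. of Math. 143 (1996).

\bibitem{ZZ} T. Zhang and A. Zimmer, \emph{Regularity of limit sets of Anosov representations}, arXiv:1903.11021.

\end{thebibliography}

\end{document}
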